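\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,algorithm,algpseudocode}
\usepackage[margin=1in]{geometry}
\newtheorem{Rem}{Remark}
\newtheorem{Assum}{Assumption}
\newtheorem{Prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\def\cT{\mathcal T}
\def\cM{\mathcal M}
\def\cC{\mathcal C}
\def\cD{\mathcal D}
\def\Poi{\operatorname{Poi}}
\def\cost{\operatorname{cost}}
\def\defi{\operatorname{def}}

\begin{document}

\title{\textbf{Simulation-free extrapolation for optimal transport and monotonicity testing with fewer observations than categories}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Learning a distribution on $k$ categories to a fixed accuracy takes order $k$ observations, whereas the total variation distance between two distributions can be estimated from order $k/\log k$. It has remained unknown whether any saving is possible for a general transport cost, or for testing monotonicity over a general partial order. We answer both questions affirmatively. For every bounded cost matrix and every partial order, the optimal transport cost and the distance to monotonicity can be estimated within $\varepsilon$ from $k/\log^{(h)}k=o(k)$ observations, where the logarithm is iterated $h=O(1/\varepsilon)$ times. The estimator treats the observed counts as misclassified counts from a larger sample and extrapolates deterministically to that sample. Graph containers reduce the global optimization to local terms on which the extrapolation can act. We also prove that the logarithmic saving does not extend to general metrics: for every $\delta>0$, some fixed accuracy requires more than $k/(\log k)^\delta$ observations. At small fixed accuracy, the sample complexity of optimal transport therefore lies strictly between the two previously known orders.
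\end{abstract}

\noindent\textbf{Keywords:} distribution testing; extrapolation; graph containers; optimal transport; partial order.

\section{Introduction}
Distributions on many categories are often compared through a known relation among the categories. A dissimilarity leads to a transport cost, and an ordering leads to a hypothesis of monotonicity. When there are more categories than observations, most categories are never seen and the empirical distribution is inconsistent. A single summary of the distribution may still be estimable. We show that both summaries are, whatever the dissimilarity or the ordering.

\subsection{Transport costs on large categorical domains}
The simplest transport cost charges one unit for any change of category and equals the total variation distance. Valiant and Valiant (2011) showed that order $k/\log k$ observations are necessary and sufficient to estimate it to a small fixed accuracy. This gain over the plug-in estimator is known as sample size enlargement (Jiao et al., 2018).

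The argument uses the fact that total variation is a sum with one term per category. A general transport cost is the value of a linear program that couples all categories. To our knowledge, the best bounds for an arbitrary cost, or an arbitrary metric, have been the $O(k)$ obtained by learning both distributions and the $\Omega(k/\log k)$ inherited from total variation.

\subsection{Monotonicity over a partial order}
A distribution $p$ is monotone for a partial order $\preceq$ if $i\preceq j$ implies $p_i\le p_j$. Bhattacharyya et al.\ (2011) studied the number of observations needed to test this property on a general order. They proved a nearly linear lower bound, which Aliakbarpour et al.\ (2019) improved to $\Omega(k/\log k)$. Sublinear tests are known for particular families, including grids, the Boolean cube and bipartite orders of bounded degree. These papers leave unresolved whether every partial order admits a test with $o(k)$ observations.

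The two problems share a difficulty. Each category may interact with an unbounded number of others, and the interactions that matter depend on the unknown distribution.

\subsection{Our contribution}
We start from the simulation-free extrapolation of Zhao and Wang (2025). They observe that further misclassification acts on means through a known linear map. The resulting trajectory can be computed without pseudo-data and extrapolated to the error-free endpoint. We apply this idea with subsampling as the misclassification mechanism and obtain four results.
\begin{enumerate}
\item The matching number of a hidden induced subgraph of any known bipartite graph can be estimated from very noisy labels, with no restriction on degrees (Proposition~\ref{prop:core}).
\item Every transport cost with values in $[0,1]$ can be estimated to any fixed accuracy from $o(k)$ observations (Theorem~\ref{thm:upper}).
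\item The rate $k/\log k$ is unattainable for general metrics. No fixed power of $\log k$ can be saved at all accuracies (Theorem~\ref{thm:lower}).
\item Monotonicity over every partial order can be tested from $o(k)$ observations. The same number suffices to estimate the distance to monotonicity (Theorem~\ref{thm:mono}).
\end{enumerate}
These results decide whether sublinear estimation is possible. They do not determine its exact rate.

Section~\ref{sec:background} surveys earlier work and fixes notation. The estimator is built in Section~\ref{sec:method} and the lower bound in Section~\ref{sec:lower}. Section~\ref{sec:mono} treats partial orders, and Section~\ref{sec:discussion} discusses what remains open. The Appendix contains all proofs.

\section{Background}\label{sec:background}
\subsection{Literature review on estimation from small samples}
Extrapolation to a larger sample goes back to Good and Toulmin (1956). Orlitsky et al.\ (2016) extended its range for the number of unseen species, and Hao et al.\ (2018) applied it to general additive functionals. Jiao et al.\ (2018) determined the minimax rate for total variation.

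Sommerfeld and Munk (2018) developed inference for transport costs when $k$ is fixed. Do Ba et al.\ (2011) studied sample complexity in $\mathbb R^d$, and Hundrieser et al.\ (2024) bounded the plug-in error by the entropy of the dual potentials. Niles-Weed and Rigollet (2022) raised the question of sample size enlargement for Wasserstein distances on a Euclidean cube; see also Manole and Niles-Weed (2024) and Kato and Wang (2026). That question fixes the space and lets the error vanish. We fix the error and allow arbitrary spaces of growing size.

Batu et al.\ (2004) initiated monotonicity testing for distributions. Acharya et al.\ (2015) gave optimal tests on grids, and Rubinfeld and Vasilyan (2020) obtained sublinear procedures on the Boolean cube. The work closest to Theorem~\ref{thm:mono} is Aliakbarpour et al.\ (2019), whose bound for bipartite orders grows with the maximum degree.

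\subsection{Target parameters and notation}
Let $p,q$ be probability vectors on $[k]=\{1,\ldots,k\}$. For a known matrix $c\in[0,1]^{k\times k}$, the transport cost is
\[
\cT_c(p,q)=\min\Big\{\sum_{i,j}c_{ij}\gamma_{ij}:\ \gamma\text{ is a coupling of }p\text{ and }q\Big\}.
\]
When $c$ is a metric, this is the Wasserstein distance $W_1$. For a known partial order on $[k]$, the distance to monotonicity is
\[
\cM(p)=\min\{\tfrac12\|p-g\|_1:\ g\text{ is a monotone probability vector}\}.
\]
Let $n_{\cT}(k,\varepsilon)$ be the least $n$ with the following property. For every $c$, some estimator based on $n$ independent draws from each of $p$ and $q$ has error at most $\varepsilon$ with probability at least $2/3$, for all $p,q$. Define $n_{\cM}(k,\varepsilon)$ in the same way, with the worst partial order in place of the worst cost.

We write $\log^{(h)}$ and $\exp^{(h)}$ for $h$-fold iterates, and $x(B)=\sum_{v\in B}x_v$. We use K\"onig's theorem: in a bipartite graph, the matching number equals the minimum size of a vertex cover, whether integral or fractional. Its weighted form is the max-flow min-cut theorem.

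\section{Method}\label{sec:method}
\subsection{The extrapolation step}
Let $N\sim\Poi(\lambda)$ be the count of one category, and let $A\geq 2$ be an integer. Let $\Pi^\eta$ be the transition matrix on counts that retains each observation with probability $s=A^{-\eta}$. Then $\Pi\Pi^\eta=\Pi^{1+\eta}$, and $N$ is distributed as a latent $\Poi(A\lambda)$ count misclassified by $\Pi$.

Given $N$, a further application of $\Pi^\eta$ empties the category with probability $(1-s)^N$, where $0^0=1$. This gives the mean-scale trajectory
\begin{equation}\label{eq:trajectory}
E(1-s)^N=e^{-s\lambda}.
\end{equation}
The admissible range is $0\le s\le1$, and the error-free endpoint $\eta=-1$ is $s=A$. The following lemma extrapolates from an admissible grid to $s\le A$.

\begin{lemma}[Extrapolated label probabilities]\label{lem:extra}
Let $H$ be a positive integer, $T=AH$ and $L=10AT$. There are a nonnegative integer $z(N)$ and a vector $\widehat\pi(N)$ indexed by $\{0,\ldots,T\}$, whose entries are linear combinations of $(1-a/L)^N$, $a=0,\ldots,L$, with the following properties.
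\begin{enumerate}
\item[(i)] $\|\widehat\pi(N)\|_1\le\exp(20T^2)$ for every $N$.
\item[(ii)] For every $\lambda\ge0$, the mean $\pi(\lambda)=E\widehat\pi(N)$ is a probability vector.
\item[(iii)] If $X$ has law $\pi(\lambda)$, then
\[
E|z(N)+X-A\lambda|\le A\lambda/\sqrt H+\sqrt{A\lambda}+2.
\]
\end{enumerate}
\end{lemma}

Thus $z(N)+X$ serves as a count from the enlarged sample. The offset $z(N)$ is observed. The label $X$ is latent, but its law has a bounded unbiased estimator.

\begin{Rem}[Signed weights]
The vector $\widehat\pi(N)$ may have negative entries. Only its mean must be a probability vector. The label $X$ appears in the analysis and is never generated.
\end{Rem}

\subsection{Estimation of a matching number}
Both target parameters reduce to the following setting.

\begin{Assum}[Labelled graph]\label{ass:graph}
There are $\kappa$ units with independent latent labels $X_1,\ldots,X_\kappa$ in a finite set. A known bipartite graph $G$ has node set $V$ with $|V|\le Q\kappa$, where $Q\ge3$. Each node is either always active or controlled by one unit. In the second case, its activity is a known function of that unit's label. Each unit controls at most $Q$ nodes.
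\end{Assum}

\begin{Assum}[Two replicates]\label{ass:rep}
For each unit we observe vectors $\widehat\pi_i$ and $\widehat\pi_i'$ of $\ell_1$ norm at most $Q$, each with mean equal to the law of $X_i$. All these vectors and all labels are mutually independent.
\end{Assum}

Let $x\in\{0,1\}^V$ indicate the active nodes. Let $\nu_x(D)$ be the matching number of the graph induced by the active nodes of $D\subseteq V$. The target is $\nu=\nu_x(V)$. Define
\[
\cost_x(D)=x(V\setminus D)+\nu_x(D).
\]
Deleting a node lowers a matching number by at most one. Hence
\begin{equation}\label{eq:cost}
\nu\le\cost_x(D')\le\cost_x(D)+x(D\setminus D')\qquad\text{for }D'\subseteq D.
\end{equation}
If $D$ contains a maximum independent set $I$ of the active graph, K\"onig's theorem gives
\begin{equation}\label{eq:exact}
\cost_x(D)=x(V)-|I|=\nu.
\end{equation}
The next lemma is the graph container lemma, whose method is due to Kleitman and Winston (1982).

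\begin{lemma}[Containers]\label{lem:cont}
For $\Delta\ge1$ there is a family $\cC(\Delta)$ of at most $(e\Delta)^{|V|/\Delta}$ subsets of $V$, each inducing a graph of maximum degree at most $\Delta$, such that every independent set of $G$ lies in some member.
\end{lemma}

\begin{lemma}[Local representation]\label{lem:local}
Suppose that $G[D]$ has maximum degree at most $\Delta$, and let $R\ge1$ be an integer. There are known functions $f_v(x)\in[0,\Delta+1]$ such that, for all $x$,
\[
0\le\sum_{v\in V}f_v(x)-\cost_x(D)\le(\Delta+1)|V|/\sqrt R.
\]
For $v\notin D$, $f_v(x)=x_v$. For $v\in D$, $f_v$ depends only on nodes within distance $R$ of $v$ in $G[D]$.
\end{lemma}

Take $R=\lceil(\Delta+1)^2Q^4\rceil$. Let $U_v$ be the set of units controlling the nodes on which $f_v$ depends, and regard $f_v$ as a function of their labels. The extrapolated cost is
\begin{equation}\label{eq:costhat}
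\widehat{\cost}_\Delta(D)=\sum_{v\in V}\ \sum_{(a_i)_{i\in U_v}}f_v\big((a_i)_{i\in U_v}\big)\prod_{i\in U_v}\widehat\pi_i'(a_i).
\end{equation}
By independence, its mean is $E\sum_vf_v(x)$.

Our bound on the fluctuations of \eqref{eq:costhat} is too large to hold uniformly over $\cC(\Delta)$. We therefore search over containers of a much higher degree, which are far fewer, and trim each of them before extrapolating. Fix an integer $J\ge1$ and put
\[
\Delta_1=Q^{20},\qquad \Delta_{j+1}=\exp^{(3)}(\Delta_j),\qquad
\cD_j=\{C_j\cap\cdots\cap C_{J+1}:\ C_l\in\cC(\Delta_l)\}.
\]

\begin{algorithm}[ht]
\caption{Extrapolated matching number}\label{alg:core}
\begin{algorithmic}
\State \textbf{Step 1:} For each controlled node $v$, let $\widehat x_v$ be the sum of $\widehat\pi_i$ over the labels that activate $v$, where $i$ is its unit. Set $\widehat x_v=1$ for the other nodes.
\State \textbf{Step 2:} For each $j\le J$ and $D\in\cD_{j+1}$, choose $C\in\cC(\Delta_j)$ minimizing $\widehat x(D\setminus C)$, and set $D^{(j)}=D\cap C$.
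\State \textbf{Step 3:} Return the minimum $\widehat\nu$ of $\widehat{\cost}_{\Delta_j}(D^{(j)})$ over these pairs $(j,D)$.
\end{algorithmic}
\end{algorithm}

\begin{Prop}[Accuracy of the extrapolated matching number]\label{prop:core}
Suppose that Assumptions~\ref{ass:graph} and~\ref{ass:rep} hold and $\kappa\ge\Delta_{J+1}$. With probability at least $1-4Je^{-\sqrt\kappa}$,
\[
|\widehat\nu-\nu|\le\nu/J+4\kappa/Q.
\]
\end{Prop}

\subsection{Estimation of the transport cost}\label{sec:ot}
Regard the $k$ source categories and the $k$ target categories as $2k$ distinct units. For $w\in[0,\infty)^{2k}$, let
\[
F(w)=\max\big\{\langle w,y\rangle:\ y\in[0,1]^{2k},\ y_i+y_j\le1+c_{ij}\text{ for all sources }i\text{ and targets }j\big\}.
\]
This function is positively homogeneous and $1$-Lipschitz in $\ell_1$.

Fix a positive integer $m$, and let $Z_i=z_i+X_i$ with integers $z_i\ge0$ and $0\le X_i\le T$. The \emph{transport graph} has nodes $(i,t,a)$ for $t\in[z_i+T]$ and $a\in[m]$. Such a node is active when $t\le Z_i$. A source node $(i,t,a)$ is joined to a target node $(j,t',a')$ when $a+a'>m(1+c_{ij})$.

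\begin{lemma}[Transport as a matching number]\label{lem:ot}
We have $F(p,q)=1+\cT_c(p,q)$. The matching number $\nu$ of the active transport graph satisfies
\[
0\le F(Z)-\|Z\|_1+\nu/m\le\|Z\|_1/m.
\]
\end{lemma}

For a target accuracy $\varepsilon\in(0,1)$, set
\begin{equation}\label{eq:param}
\begin{gathered}
m=J=\lceil200/\varepsilon\rceil,\qquad A=\lfloor\log^{(3m+3)}k\rfloor,\qquad H=m^2,\\
T=AH,\qquad S=m^2k,\qquad Q=\exp(20T^2).
\end{gathered}
\end{equation}
Here $S$ is the size of the enlarged sample.

\begin{algorithm}[ht]
\caption{Extrapolated transport cost}\label{alg:ot}
\begin{algorithmic}
\State \textbf{Step 1:} From each distribution draw three independent samples of size $\Poi(S/A)$, with counts $N_i,N_i',N_i''$.
\State \textbf{Step 2:} Compute $z_i=z(N_i)$, $\widehat\pi_i=\widehat\pi(N_i')$ and $\widehat\pi_i'=\widehat\pi(N_i'')$ from Lemma~\ref{lem:extra}. Return $0$ if $\|z\|_1>3S$.
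\State \textbf{Step 3:} Apply Algorithm~\ref{alg:core} to the transport graph and return $1-\widehat\nu/(mS)$.
\end{algorithmic}
\end{algorithm}

\begin{theorem}[Sublinear estimation of every transport cost]\label{thm:upper}
Fix $\varepsilon\in(0,1)$ and let $h=3\lceil200/\varepsilon\rceil+4$. For all sufficiently large $k$,
\[
n_{\cT}(k,\varepsilon)\le k/\log^{(h)}k.
\]
\end{theorem}

\begin{Rem}[Comparison with the plug-in estimator]
Let $c_{ij}=1\{i\ne j\}$ and let $p=q$ be uniform. With $o(k)$ observations the two samples are nearly disjoint, so the plug-in estimate tends to one although the target is zero.
\end{Rem}

\subsection{Connection with other methods}
Adding error and extrapolating back is the principle of SIMEX (Cook and Stefanski, 1994) and MCSIMEX (K\"uchenhoff et al., 2006). We follow Zhao and Wang (2025) in computing the trajectory exactly on the mean scale. Their consistency theorem assumes that the extrapolation family represents the trajectory. Lemma~\ref{lem:extra} instead bounds the extrapolation error uniformly in $\lambda$. It is a variant of Good--Toulmin extrapolation and uses the Chebyshev approximation of monomials presented by Sachdeva and Vishnoi (2014).

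Local approximation of matchings in graphs of bounded degree is well known (Parnas and Ron, 2007; Nguyen and Onak, 2008). Blais and Seth (2023) used containers for testing dense graphs. Choosing one of several rapidly growing scales resembles the strong regularity argument of Alon et al.\ (2000). The new step is Algorithm~\ref{alg:core}, which combines these tools so that extrapolation applies without a degree bound.

\section{Limits of sample size enlargement}\label{sec:lower}
\subsection{A hidden direction on the cube}
The lower bound uses a transport problem whose value depends on a sign that no small set of coordinates reveals. Order $\{-1,1\}^d$ coordinatewise, and let $u$ be uniform on it. For $\beta\in\mathbb R^d$, define
\[
\Psi(\beta)=\max_{U}E_u\big[1\{u\in U\}\sin\langle\beta,u\rangle\big],
\]
where $U$ ranges over upward closed sets.

\begin{lemma}[Hidden direction]\label{lem:hidden}
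For all large $d$, with $K=\lfloor d^{1/10}\rfloor$, there is a random $\beta\in\mathbb R^d$ such that:
\begin{enumerate}
\item[(i)] for any $r\le K$ points $u_1,\ldots,u_r$ of the cube, with repetitions allowed, $E\prod_{l=1}^r\sin\langle\beta,u_l\rangle$ is unchanged when $\beta$ is replaced by $-\beta$;
\item[(ii)] $E\Psi(\beta)-E\Psi(-\beta)\ge1/100$.
\end{enumerate}
\end{lemma}

\subsection{Results}
We begin with moment matching on a single category, as in lower bounds for additive functionals (Wu and Yang, 2019). Copies of this instance are then placed at the points of a cube, and the construction is repeated. Each repetition loses a constant factor in the gap between the hypotheses. In return, it raises the exponent in the bound on their statistical distance to a power greater than one.

\begin{theorem}[No universal logarithmic saving]\label{thm:lower}
For every $\delta>0$ there is $\varepsilon>0$ such that, for all sufficiently large $k$,
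\[
n_{\cT}(k,\varepsilon)>k/(\log k)^\delta.
\]
The bound holds for a metric $c$ taking values in $\{0,1/2,1\}$.
\end{theorem}

\begin{Rem}[Origins of the construction]
Linear forms with moment-matched coefficients were used in lower bounds for Boolean monotonicity testing by Chen et al.\ (2014). Lemma~\ref{lem:hidden}(i) yields bounded indistinguishability in the sense of Bogdanov et al.\ (2016). Our reduction of noisy observation to erasure follows Duc et al.\ (2014).
\end{Rem}

\section{Application to monotone distributions}\label{sec:mono}
\subsection{Reduction to a matching number}
For $w\in[0,\infty)^k$ and $\theta\in[0,1]$, define
\[
M_\theta(w)=\min_g\sum_i\{\theta(w_i-g_i)_++(1-\theta)(g_i-w_i)_+\},
\]
where $g$ ranges over nonnegative monotone vectors. This function is also positively homogeneous and $1$-Lipschitz in $\ell_1$.

Let $T'=(m+1)T$ and $l\in\{0,\ldots,m\}$. For each $i\in[k]$ and $t\in[T']$, the \emph{order graph} $G_l$ has $l$ left nodes of type $(i,t)$, which are active when $t\le Z_i$. It also has $m-l$ right nodes of type $(i,t)$, which are active when $t>Z_i$. A left node of type $(i,t)$ is joined to a right node of type $(j,t')$ when $i\preceq j$ and $t'\le t$. Let $\nu_l$ be the matching number of the active graph.

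\begin{lemma}[Monotonicity as a matching number]\label{lem:mono}
We have $0\le\cM(p)-\max_lM_{l/m}(p)\le2/m$. For every nonnegative integer vector $Z$,
\[
M_{l/m}(Z)=\nu_l/m+M_{l/m}\big((Z-T')_+\big).
\]
\end{lemma}

\subsection{Results}
Run the first two steps of Algorithm~\ref{alg:ot} on $p$, apply Algorithm~\ref{alg:core} to each $G_l$, and return
\[
\widehat\cM=S^{-1}\max_l\big\{\widehat\nu_l/m+M_{l/m}\big((z-T')_+\big)\big\}.
\]

\begin{theorem}[Sublinear testing on every partial order]\label{thm:mono}
With $\varepsilon$ and $h$ as in Theorem~\ref{thm:upper}, for all sufficiently large $k$,
\[
n_{\cM}(k,\varepsilon)\le k/\log^{(h)}k.
\]
In particular, $o(k)$ observations suffice to distinguish $\cM(p)=0$ from $\cM(p)\ge\varepsilon$, uniformly over partial orders on $[k]$.
\end{theorem}

\section{Discussion}\label{sec:discussion}
Sample size enlargement does not require an additive functional or a geometric assumption on the categories. It holds for all bounded transport costs and all partial orders. Its size does depend on the functional: at small fixed accuracy, Theorems~\ref{thm:upper} and~\ref{thm:lower} show that $n_{\cT}(k,\varepsilon)$ is both $o(k)$ and $\omega(k/\log k)$.

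Three limitations remain. First, our bounds leave open whether the best saving for transport is an iterated logarithm, a small power of $\log k$, or something in between. Second, Theorem~\ref{thm:lower} concerns transport only, so the rate $k/\log k$ is not excluded for monotonicity testing. Third, the estimator searches a superpolynomial family of containers, and its guarantee begins at extremely large $k$. The results describe what is statistically possible and do not provide a practical procedure.

\appendix
\section{Proofs for the extrapolation and matching steps}
\subsection{Proof of Lemma~\ref{lem:extra}}
Put $w=e^{-\lambda/H}$ and $b_j=\binom Tj(1-w)^jw^{T-j}$ for $j=0,\ldots,T$. Expand these polynomials in powers of $w$. The absolute values of all their coefficients sum to $3^T$.

Let $u=e^{-\lambda/L}$. For $l\le T$ we have $w^l=u^r$, where $r=lL/H$ is an integer at most $AL$. Let $P_a$ be the Chebyshev polynomial of degree $a$, and let $Y_r$ be a sum of $r$ independent uniform signs. The identity $(\cos t)^r=E\cos(tY_r)$ gives $u^r=EP_{|Y_r|}(u)$. Discard the terms with $|Y_r|>L$. By Hoeffding's inequality, the error on $[0,1]$ is at most
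\[
2e^{-L/(2A)}=2e^{-5T}.
\]
The remaining polynomial has degree at most $L$. By the Chebyshev recurrence, the absolute values of its coefficients sum to at most $3^L$.

Substitute these polynomials into $b_j$, and replace each $u^a$ by $(1-a/L)^N$. Call the result $g_j(N)$. By \eqref{eq:trajectory},
\[
\sum_j|g_j(N)|\le3^{T+L},\qquad \sum_j|Eg_j(N)-b_j|\le\gamma:=2(3e^{-5})^T.
\]
Define
\[
\widehat\pi_j=\frac{g_j+\gamma}{1+(T+1)\gamma}\quad(j\ge1),\qquad \widehat\pi_0=1-\sum_{j\ge1}\widehat\pi_j.
\]
Then $\|\widehat\pi\|_1\le3^{T+L+1}\le\exp(20T^2)$, which is (i). The means $\pi_j$ for $j\ge1$ are nonnegative and sum to at most one, which gives (ii).

Moreover, $\sum_{j\ge1}|\pi_j-b_j|\le2(T+1)\gamma$. We can therefore couple $X$ with $B\sim\operatorname{Bin}(T,1-w)$ so that
\[
E|X-B|\le2T(T+1)\gamma\le1.
\]
Also $\operatorname{Var}B\le EB=AH(1-w)\le A\lambda$.

Finally, let $\rho(N)=N-H\{1-(1-1/H)^N\}$ and $z(N)=\lfloor A\rho(N)\rfloor$. We have $\rho(0)=0$ and
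\[
0\le\rho(N+1)-\rho(N)=1-(1-1/H)^N\le\min(1,N/H).
\]
Thus $z(N)\ge0$. The Poincar\'e inequality for the Poisson law gives
\[
\operatorname{Var}\rho(N)\le\lambda E\{\rho(N+1)-\rho(N)\}^2\le\lambda^2/H.
\]
Since $AE\rho(N)+EB=A\lambda$, the triangle inequality proves (iii). \qed

\subsection{Proof of Lemma~\ref{lem:cont}}
For $B\subseteq V$, let $\Gamma(B)$ be its set of neighbors. Let $C(B)$ consist of the nodes outside $\Gamma(B)$ that have at most $\Delta$ neighbors outside $\Gamma(B)$. Then $G[C(B)]$ has maximum degree at most $\Delta$. Take $\cC(\Delta)=\{C(B):|B|\le|V|/\Delta\}$. The usual bound on binomial sums gives the stated cardinality.

Given an independent set $I$, start with $B=\emptyset$. While some node of $I$ has more than $\Delta$ neighbors outside $\Gamma(B)$, add it to $B$. Each addition enlarges $\Gamma(B)$ by more than $\Delta$ nodes, so the final set has $|B|\le|V|/\Delta$. Independence gives $I\cap\Gamma(B)=\emptyset$, and the stopping rule then gives $I\subseteq C(B)$. \qed

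\subsection{Proof of Lemma~\ref{lem:local}}
For $y\in[0,1]^D$, consider the convex function
\[
\Phi(y)=\sum_{v\in D}x_vy_v+\sum_{uv\text{ an edge of }G[D]}x_ux_v(1-y_u-y_v)_+.
\]
If an active edge has $y_u+y_v<1$, raising $y_u$ to $1-y_v$ does not increase $\Phi$. Hence $\min\Phi$ is the fractional vertex cover number of the active graph on $D$, which is $\nu_x(D)$.

A subgradient $g(y)$ has coordinates $x_v-\sum_{u\sim v}x_ux_v1\{y_u+y_v<1\}$, where the sum is over neighbors in $D$. Thus $\|g(y)\|_2^2\le(\Delta+1)^2|D|$. Put $\alpha=\{(\Delta+1)\sqrt R\}^{-1}$ and $y^0=0$. Obtain $y^{t+1}$ by clipping each coordinate of $y^t-\alpha g(y^t)$ to $[0,1]$. For a minimizer $y^*$,
\[
\|y^{t+1}-y^*\|_2^2\le\|y^t-y^*\|_2^2-2\alpha\{\Phi(y^t)-\Phi(y^*)\}+|D|/R.
\]
Sum over $t<R$ and use convexity. The average $\bar y$ of $y^0,\ldots,y^{R-1}$ satisfies
\[
0\le\Phi(\bar y)-\nu_x(D)\le(\Delta+1)|D|/\sqrt R.
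\]
For $v\in D$, let $f_v$ be $x_v\bar y_v$ plus half of each edge term of $\Phi(\bar y)$ incident to $v$. By induction, $y_v^t$ depends only on nodes within distance $t$ of $v$. This proves the locality claim. \qed

\subsection{Proof of Proposition~\ref{prop:core}}
Lemma~\ref{lem:cont} and $\Delta_j\ge Q^{20}$ show that both $\log|\cC(\Delta_j)|$ and $\log|\cD_j|$ are at most
\begin{equation}\label{eq:entropy}
Q\kappa\sum_{l\ge j}\frac{\log(e\Delta_l)}{\Delta_l}\le\frac{\kappa}{\sqrt{\Delta_j}}.
\end{equation}

\emph{First replicate.} For a fixed $B\subseteq V$, the difference $\widehat x(B)-x(B)$ is a sum of $\kappa$ independent centered terms, each at most $2Q^2$ in absolute value. By Hoeffding's inequality, its absolute value exceeds $\kappa/Q$ with probability at most $2\exp\{-\kappa/(8Q^6)\}$. For each $j$, Step~2 involves at most $\exp(2\kappa/Q^{10})$ pairs $(D,C)$. Outside an event of probability $2Je^{-\sqrt\kappa}$, therefore,
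\begin{equation}\label{eq:linear}
|\widehat x(D\setminus C)-x(D\setminus C)|\le\kappa/Q
\end{equation}
for all $j\le J$, $D\in\cD_{j+1}$ and $C\in\cC(\Delta_j)$.

\emph{Second replicate.} Condition on the first replicate. This fixes the sets $D^{(j)}$ and leaves the joint law of the labels and the second replicate unchanged. Fix one such set, and write $\Delta=\Delta_j$ and $b=(\Delta+1)^R$.

Each $U_v$ has at most $b$ elements, so the $v$th term of \eqref{eq:costhat} is at most $(\Delta+1)Q^b$ in absolute value. Each unit belongs to at most $Qb$ of the sets $U_v$. Changing one pair $(X_i,\widehat\pi_i')$ therefore changes the centered variable $\widehat{\cost}_\Delta(D^{(j)})-\sum_vf_v(x)$ by at most
\[
B_j=3(\Delta+1)bQ^{b+1}.
\]
Since $R\le\Delta^3$ and $\Delta\ge Q^{20}\ge 3^{20}$, we have $QB_j\le\exp^{(2)}(\Delta^4)\le\Delta_{j+1}^{1/4}$. By the bounded differences inequality, a deviation larger than $\kappa/Q$ has probability at most $2\exp(-2\kappa/\sqrt{\Delta_{j+1}})$.

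Take a union bound over $\cD_{j+1}$ using \eqref{eq:entropy}, and recall that $\Delta_{j+1}\le\kappa$. The error in Lemma~\ref{lem:local} is at most $\kappa/Q$. Outside an event of probability $2Je^{-\sqrt\kappa}$, we obtain
\begin{equation}\label{eq:nonlinear}
|\widehat{\cost}_{\Delta_j}(D^{(j)})-\cost_x(D^{(j)})|\le2\kappa/Q
\end{equation}
for all $j\le J$ and $D\in\cD_{j+1}$.

\emph{Choice of scale.} Assume \eqref{eq:linear} and \eqref{eq:nonlinear}. By \eqref{eq:cost}, $\widehat\nu\ge\nu-2\kappa/Q$.

For the other direction, let $I$ be a maximum independent set of the active graph. Choose $C_l\in\cC(\Delta_l)$ containing $I$, and put $D_j=C_j\cap\cdots\cap C_{J+1}$. The $J$ sets $D_{j+1}\setminus D_j=D_{j+1}\setminus C_j$ are disjoint and avoid $I$. Together they contain at most $x(V)-|I|=\nu$ active nodes. Hence $x(D_{j+1}\setminus C_j)\le\nu/J$ for some $j\le J$.

Let $D=D_{j+1}$. The choice in Step~2 and \eqref{eq:linear} give $x(D\setminus D^{(j)})\le\nu/J+2\kappa/Q$. By \eqref{eq:exact}, $\cost_x(D)=\nu$. Equations \eqref{eq:cost} and \eqref{eq:nonlinear} now give $\widehat\nu\le\nu+\nu/J+4\kappa/Q$. \qed

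\section{Proofs of the upper bounds}
\subsection{Proof of Lemma~\ref{lem:ot}}
Linear programming duality expresses $\cT_c(p,q)$ as the maximum of $\langle p,\varphi\rangle+\langle q,\psi\rangle$ subject to $\varphi_i+\psi_j\le c_{ij}$. This gives $F(p,q)\le1+\cT_c(p,q)$. We may choose an optimal pair with
\[
\varphi_i=\min_j(c_{ij}-\psi_j),\qquad \psi_j=\min_i(c_{ij}-\varphi_i),\qquad \max_j\psi_j=0.
\]
Then $\varphi\in[0,1]^k$ and $\psi\in[-1,0]^k$, so $y=(\varphi,\psi+1)$ attains equality.

Let $F_m$ be defined as $F$, with the coordinates of $y$ restricted to multiples of $1/m$. Rounding down gives $0\le F(Z)-F_m(Z)\le\|Z\|_1/m$. For a feasible $y$ on this grid, the active nodes $(i,t,a)$ with $a\le my_i$ form an independent set of size $m\langle Z,y\rangle$.

Conversely, take an independent set of active nodes. Let $my_i$ be the largest $a$ it uses at unit $i$, or zero if there is none. Then $y$ is feasible and the set has at most $m\langle Z,y\rangle$ nodes. Thus $mF_m(Z)$ is the independence number of the active graph, which equals $m\|Z\|_1-\nu$. \qed

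\subsection{Proof of Lemma~\ref{lem:mono}}
We first show that
\[
\cM(p)=\min_g\max\Big\{\sum_i(p_i-g_i)_+,\ \sum_i(g_i-p_i)_+\Big\},
\]
where $g$ is nonnegative and monotone. When $g$ has total mass one, both sums equal $\|p-g\|_1/2$. When its mass exceeds one, the second sum is the larger, and scaling $g$ down to mass one does not increase it. When its mass is below one, the first sum is the larger, and adding a constant to reach mass one does not increase it. This proves the identity.

We may restrict $g$ to $[0,1]^k$, so the minimax theorem gives $\cM(p)=\max_\theta M_\theta(p)$. The function $\theta\mapsto M_\theta(p)$ is concave with values in $[0,1]$. Move from a maximizer toward the farther endpoint of $[0,1]$ until a multiple of $1/m$ is reached. By concavity, the loss is at most $2/m$.

For the second assertion, put $Y=\min(Z,T')$ coordinatewise. The loss defining $M_\theta$ splits exactly when both $Z$ and $g$ are separated into their parts below and above $T'$. Both parts of $g$ are monotone. Together with subadditivity of $M_\theta$, this gives
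\[
M_\theta(Z)=M_\theta(Y)+M_\theta\big((Z-T')_+\big).
\]
In $M_\theta(Y)$ we may take $g\le T'$. We may also take $g$ integral: replacing $g$ by $\lfloor g+\zeta\rfloor$, with a single $\zeta$ uniform on $[0,1)$, preserves monotonicity and the expected loss.

Given such a $g$, select the left nodes of type $(i,t)$ with $g_i<t\le Y_i$ and the right nodes of type $(j,t')$ with $Y_j<t'\le g_j$. An uncovered active edge would give $t'\le t\le g_i\le g_j<t'$, which is impossible. The selected nodes therefore form a vertex cover. Its size is $m$ times the loss of $g$ at $\theta=l/m$.

Conversely, take any vertex cover of the active graph. Let $g_j$ be the largest $t$ for which some active left node of type $(i,t)$ with $i\preceq j$ lies outside the cover, or zero if there is none. Then $g$ is monotone, and the cover contains every node selected above for this $g$. K\"onig's theorem gives $\nu_l=mM_{l/m}(Y)$. \qed

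\subsection{Proof of Theorems~\ref{thm:upper} and~\ref{thm:mono}}
Use the parameters in \eqref{eq:param}, with $\varepsilon$ fixed and $k\to\infty$. Since $S/A=o(k/\log^{(h)}k)$, the Poisson sample sizes stay within the stated budget with probability tending to one. Let $w=(p,q)$ and $\kappa=2k$ for transport, and let $w=p$ and $\kappa=k$ for monotonicity. The counts are independent Poisson variables with means $\lambda_i=Sw_i/A$.

Introduce independent labels $X_i\sim\pi(\lambda_i)$, independent of the data, and put $Z=z+X$. Lemma~\ref{lem:extra}(iii) and the Cauchy--Schwarz inequality give
\[
E\|Z-Sw\|_1\le2S/m+\sqrt{4kS}+4k\le8S/m.
\]
With probability at least $0.9$, therefore,
\begin{equation}\label{eq:good}
\|Z-Sw\|_1\le80S/m,\qquad\text{and hence}\qquad\|z\|_1\le\|Z\|_1\le3S.
\end{equation}

Condition on any $z$ with $\|z\|_1\le3S$. The transport graph has at most $m(3S+2kT)$ nodes. Those with $t\le z_i$ are always active, and each unit controls $mT$ others. Each order graph has $mT'$ nodes per unit. Thus Assumption~\ref{ass:graph} holds, and Lemma~\ref{lem:extra} gives Assumption~\ref{ass:rep}. For large $k$,
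\[
\Delta_1=\exp(400A^2m^4)\le\exp^{(2)}(A),\qquad \Delta_{J+1}\le\exp^{(3m+2)}(A)\le k.
\]
Proposition~\ref{prop:core} therefore applies to each of the at most $m+1$ graphs, with total failure probability tending to zero. Every matching number involved is at most $m\|Z\|_1$. With probability at least $0.9-o(1)$, both \eqref{eq:good} and
\begin{equation}\label{eq:nuerr}
|\widehat\nu-\nu|/(mS)\le4/m
\end{equation}
hold for all the graphs. These bounds are uniform in the distributions, the cost and the order.

For transport, \eqref{eq:good} gives
\[
|F(Z)/S-1-\cT_c(p,q)|\le80/m,\qquad \big|\|Z\|_1/S-2\big|\le80/m.
\]
Lemma~\ref{lem:ot} adds an error of at most $3/m$, and \eqref{eq:nuerr} adds at most $4/m$. The total is at most $167/m\le\varepsilon$.

For monotonicity, $(Z_i-T')_+$ and $(z_i-T')_+$ differ by at most $T$, and they differ only when $z_i>mT$. There are at most $3S/(mT)$ such indices, so the two vectors are within $3S/m$ in $\ell_1$. Lemma~\ref{lem:mono}, \eqref{eq:good} and \eqref{eq:nuerr} give
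\[
|\widehat\cM-\cM(p)|\le(2+80+3+4)/m\le\varepsilon.
\]
For testing, run the estimator with accuracy $\varepsilon/3$ and reject when it exceeds $\varepsilon/2$. \qed

\section{Proofs for the lower bound}
\subsection{Proof of Lemma~\ref{lem:hidden}}
Let $\sigma=1/10$ and $a=\sigma\sqrt{101/d}$. Let $\mu_0$ put mass $1/101$ at $a$ and mass $100/101$ at $-a/100$. This law has mean zero. Its sine moments $r_j=\int\sin(jt)\,d\mu_0(t)$ therefore satisfy $|r_j|\le(Ka)^3/6$ for $1\le j\le K$.

At the points $t_l=2\pi l/(2K+1)$, $l=0,\ldots,2K$, add the nonnegative masses
\[
\frac{(Ka)^3}{6}-\frac{2}{2K+1}\sum_{j=1}^Kr_j\sin(jt_l).
\]
By discrete orthogonality, they cancel the first $K$ sine moments. Their total is at most $K^4a^3=o(1/d)$. Normalize the resulting measure, and draw the coordinates of $\beta$ independently from it.

The characteristic function of $\beta$ is real at every integer vector with entries in $[-K,K]$, so it agrees there with that of $-\beta$. Expanding the sines into exponentials proves (i).

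For (ii), write $\beta=\beta^+-\beta^-$ for the positive and negative parts. With probability tending to one, no coordinate comes from the added masses. Hence $\|\beta^+\|_2\to\sigma$ and $\|\beta^-\|_2\to\sigma/10$ in probability. For any fixed $v\in\mathbb R^d$, the bound $E_u\langle v,u\rangle^4\le3\|v\|_2^4$ and H\"older's inequality give
\[
E_u|\sin\langle v,u\rangle-\langle v,u\rangle|\le\|v\|_2^3/2,\qquad E_u|\langle v,u\rangle|\ge\|v\|_2/\sqrt3.
\]
For an upward closed $U$, the vector $E_u[1\{u\in U\}u]$ has nonnegative entries. Its norm is at most $1/2$ by Bessel's inequality. Therefore
\[
\Psi(-\beta)\le\|\beta^-\|_2/2+\|\beta\|_2^3/2.
\]
The choice $U=\{u:\langle\beta^+,u\rangle\ge0\}$ gives
\[
\Psi(\beta)\ge\|\beta^+\|_2/(2\sqrt3)-\|\beta^-\|_2/2-\|\beta\|_2^3/2.
\]
Since $0\le\Psi\le1$, the difference of expectations has limit inferior at least $\sigma/(2\sqrt3)-\sigma/10-2\sigma^3>1/100$. \qed

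\subsection{Proof of Theorem~\ref{thm:lower}}
Consider a bipartite graph with sides $V_L,V_R$ and nonnegative node masses $w$. Let $\phi(w)$ be the maximum total flow along its edges when the flow at each node is limited by its mass. The deficiency is
\[
\defi(w)=w(V_L)-\phi(w)=\max_{U\subseteq V_L}\{w(U)-w(\Gamma(U))\}.
\]
A \emph{block} is such a graph together with two laws for $w$, indexed by a sign $\xi=\pm1$. Its observation consists of counts $\Poi(w_v/A)$, independent given $w$. In this proof $A$ is a real parameter tending to infinity.

Put $\ell_0=A^{1/4}$ and $\ell_{j+1}=\ell_j^{1.05}$. For each fixed $j$ and all large $A$, we construct a block with $s_j$ nodes and the following properties.
\begin{enumerate}
\item[(a)] Each node mass has a mean independent of $\xi$ and second moment at most an absolute constant $C_0$.
\item[(b)] $E_+\defi-E_-\defi\ge2b_js_j$, where $b_j>0$ does not depend on $A$.
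\item[(c)] The two laws of the observation are within $e^{-\ell_j}$ in total variation.
\end{enumerate}

\emph{Initial block.} We use the classical Stieltjes densities
\[
e^{-y^{1/4}}(1\pm\sin y^{1/4})/24,\qquad y>0.
\]
Under either sign, a variable $Y$ with this density has $EY^r=(4r+3)!/6$ for all integers $r\ge0$. Indeed,
\[
\int_0^\infty t^{4r+3}e^{-t}\sin t\,dt=(4r+3)!\operatorname{Im}(1-\mathrm i)^{-4r-4}=0.
\]
The two laws differ, so $E_+(Y-y_0)_+\ne E_-(Y-y_0)_+$ for some $y_0>0$. Label the signs so that the first expectation is larger. The initial block is a single edge with left mass $Y$ and right mass $y_0$. Properties (a) and (b) follow.

The $r$th derivative of $\lambda\mapsto\Poi(\lambda)$ has $\ell_1$ norm at most $2^r$. Expand at zero through order $r-1$. The polynomial terms have equal expectations under the two signs, so the total variation distance is at most
\[
\frac{E(2Y/A)^r}{r!}\le(4r+3)^3\Big\{\frac{2(4r+3)^3}{A}\Big\}^r.
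\]
For $r=\lceil A^{1/4}\rceil$ and large $A$, this is at most $e^{-\ell_0}$.

\emph{Recursive block.} Given block $j$, put $d=\lfloor\ell_j/2\rfloor$. At each $u\in\{-1,1\}^d$, place $d$ ordinary copies of the block and $d$ mirrored copies, whose two sides are interchanged. Whenever $u\le u'$, join every left node of the ordinary copies at $u$ to every right node of the mirrored copies at $u'$. Thus $s_{j+1}=2^{d+1}ds_j$.

Given the new sign $\xi$, draw $\beta$ from Lemma~\ref{lem:hidden}. Given $\beta$, assign independent signs to the copies. Their mean is $\sin\langle\xi\beta,u\rangle$ for an ordinary copy at $u$, and its negative for a mirrored copy at $u$. Then draw the masses of the copies independently according to their signs. Property (a) is inherited. By Lemma~\ref{lem:hidden}(i), the joint law of the signs of any $K$ copies does not depend on $\xi$.

To prove (c), let $\tau=e^{-\ell_j}$. The two observation laws of a copy can be written as $(1-\tau)P+\tau P_\pm$ with a common law $P$. Call the copy revealed when the second component is selected. Copies are revealed independently of one another and of their signs. Given any revealed set of size at most $K$, the whole observation has the same law for both values of $\xi$. For large $A$, the total variation distance is therefore at most
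\[
(2^{d+1}d\,\tau)^{K+1}\le e^{-\ell_j(K+1)/2}\le e^{-\ell_{j+1}}.
\]

To prove (b), let $\alpha_u$ be the total deficiency of the ordinary copies at $u$. Let $\alpha'_u$ be that of the mirrored copies at $u$, computed before mirroring. Let $\phi_*$ be the maximum flow in the bipartite graph with edges $u\le u'$, left masses $\alpha$ and right masses $\alpha'$. We claim that the maximum flow of the new block is
\begin{equation}\label{eq:compose}
\sum_{\text{copies}}\phi(\text{copy})+\phi_*.
\end{equation}
This value is attained by using a maximum flow in each copy and routing the unused masses along the new edges.

For the reverse inequality, take a minimum weight vertex cover for $\phi_*$. If it contains the left node $u$, select all left nodes of the ordinary copies at $u$. Otherwise select a minimum weight cover in each of those copies. Treat right nodes and mirrored copies symmetrically. The result is a cover of the new block with weight \eqref{eq:compose}, proving the claim.

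The new deficiency is consequently a sum of terms that each involve one copy, plus
\[
\sum_u\alpha_u-\phi_*=\max_{U\text{ upward closed}}\sum_{u\in U}(\alpha_u-\alpha'_u).
\]
The terms involving one copy have expectations independent of $\xi$. Write the exact gap in (b) for block $j$ as $2bs_j$, so that $b\ge b_j$. Given $\beta$ and $\xi$, the variable $\alpha_u-\alpha'_u$ has mean $2dbs_j\sin\langle\xi\beta,u\rangle$ and variance at most $2dC_0s_j^2$. The displayed maximum is $1$-Lipschitz in $\ell_1$, so its expectation is
\[
s_{j+1}\{b\,E\Psi(\xi\beta)+O(d^{-1/2})\}.
\]
Lemma~\ref{lem:hidden}(ii) gives (b) with $b_{j+1}=b_j/300$ for large $A$.

\emph{Reduction to estimation.} Fix $j\ge1$ with $4/1.05^j<\delta$, and choose $A$ so that $\ell_j=2\log k$. Then
\[
A=o\{(\log k)^\delta\},\qquad \log s_j=O(\ell_{j-1})=o(\log k).
\]
Take $r=\lfloor k/s_j\rfloor$ disjoint independent copies of block $j$, all with the same sign. Add isolated nodes of zero mass to reach $k$ nodes. The two observation laws are within $rk^{-2}=o(1)$ in total variation.

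Mirroring makes the expected masses of the two sides equal, with common value
\[
W=rs_j(EY+y_0)/4\asymp k.
\]
Each of $w(V_L)$, $w(V_R)$ and $\phi(w)$ has variance $O(rs_j^2)=o(k^2)$. Let $p$ and $q$ be the left and right masses, each normalized to sum to one. Since $\phi$ is positively homogeneous and $1$-Lipschitz in $\ell_1$,
\[
\phi(p,q)=1-E_\xi\defi/W+o_P(1).
\]

Set $c=1/2$ on edges and $c=1$ on all other pairs of distinct nodes. With zero diagonal, this is a metric. Every feasible flow extends to a coupling, so $\cT_c(p,q)=1-\phi(p,q)/2$. Under the two signs, the transport cost therefore concentrates around values separated by at least
\[
b_jrs_j/W=4b_j/(EY+y_0).
\]
Put $\varepsilon=b_j/(EY+y_0)$.

With probability tending to one, the Poisson observation contains at least $W/(2A)$ points on each side. For large $k$, this exceeds $k/(\log k)^\delta$. Given the masses and the numbers of points, a random ordering turns them into independent draws from $p$ and $q$. An estimator with accuracy $\varepsilon$ that used at most $k/(\log k)^\delta$ draws would thus identify either sign with probability at least $2/3-o(1)$. This contradicts the vanishing total variation distance. \qed

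\section*{References}
\begingroup\small\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}
Acharya, J., Daskalakis, C. and Kamath, G. (2015). Optimal testing for properties of distributions. \emph{NeurIPS}.

Aliakbarpour, M., Gouleakis, T., Peebles, J., Rubinfeld, R. and Yodpinyanee, A. (2019). Towards testing monotonicity of distributions over general posets. \emph{COLT}.

Alon, N., Fischer, E., Krivelevich, M. and Szegedy, M. (2000). Efficient testing of large graphs. \emph{Combinatorica} 20.

Batu, T., Kumar, R. and Rubinfeld, R. (2004). Sublinear algorithms for testing monotone and unimodal distributions. \emph{STOC}.

Bhattacharyya, A., Fischer, E., Rubinfeld, R. and Valiant, P. (2011). Testing monotonicity of distributions over general partial orders. \emph{Innovations in Computer Science}.

Blais, E. and Seth, C. (2023). Testing graph properties with the container method. \emph{FOCS}.

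Bogdanov, A., Ishai, Y., Viola, E. and Williamson, C. (2016). Bounded indistinguishability and the complexity of recovering secrets. \emph{CRYPTO}.

Chen, X., Servedio, R. and Tan, L.-Y. (2014). New algorithms and lower bounds for monotonicity testing. \emph{FOCS}.

Cook, J. and Stefanski, L. (1994). Simulation-extrapolation estimation in parametric measurement error models. \emph{J. Amer. Statist. Assoc.} 89.

Do Ba, K., Nguyen, H. L., Nguyen, H. N. and Rubinfeld, R. (2011). Sublinear time algorithms for earth mover's distance. \emph{Theory Comput. Syst.} 48.

Duc, A., Dziembowski, S. and Faust, S. (2014). Unifying leakage models: from probing attacks to noisy leakage. \emph{EUROCRYPT}.

Good, I. J. and Toulmin, G. (1956). The number of new species, and the increase in population coverage, when a sample is increased. \emph{Biometrika} 43.

Hao, Y., Orlitsky, A., Suresh, A. T. and Wu, Y. (2018). Data amplification: a unified and competitive approach to property estimation. \emph{NeurIPS}.

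Hundrieser, S., Staudt, T. and Munk, A. (2024). Empirical optimal transport between different measures adapts to lower complexity. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 60.

Jiao, J., Han, Y. and Weissman, T. (2018). Minimax estimation of the $L_1$ distance. \emph{IEEE Trans. Inform. Theory} 64.

Kato, K. and Wang, B. (2026). Minimax rates for estimating optimal transport distances with vanishing separation. arXiv:2611.37713.

Kleitman, D. and Winston, K. (1982). On the number of graphs without 4-cycles. \emph{Discrete Math.} 41.

K\"uchenhoff, H., Mwalili, S. and Lesaffre, E. (2006). A general method for dealing with misclassification in regression: the misclassification SIMEX. \emph{Biometrics} 62.

Manole, T. and Niles-Weed, J. (2024). Sharp convergence rates for empirical optimal transport with smooth costs. \emph{Ann. Appl. Probab.} 34.

Nguyen, H. N. and Onak, K. (2008). Constant-time approximation algorithms via local improvements. \emph{FOCS}.

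Niles-Weed, J. and Rigollet, P. (2022). Estimation of Wasserstein distances in the spiked transport model. \emph{Bernoulli} 28.

Orlitsky, A., Suresh, A. T. and Wu, Y. (2016). Optimal prediction of the number of unseen species. \emph{Proc. Natl. Acad. Sci.} 113.

Parnas, M. and Ron, D. (2007). Approximating the minimum vertex cover in sublinear time and a connection to distributed algorithms. \emph{Theoret. Comput. Sci.} 381.

Rubinfeld, R. and Vasilyan, A. (2020). Monotone probability distributions over the Boolean cube can be learned with sublinear samples. \emph{ITCS}.

Sachdeva, S. and Vishnoi, N. (2014). Faster algorithms via approximation theory. \emph{Found. Trends Theor. Comput. Sci.} 9.

Sommerfeld, M. and Munk, A. (2018). Inference for empirical Wasserstein distances on finite spaces. \emph{J. R. Stat. Soc. B} 80.

Valiant, G. and Valiant, P. (2011). The power of linear estimators. \emph{FOCS}.

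Wu, Y. and Yang, P. (2019). Chebyshev polynomials, moment matching, and optimal estimation of the unseen. \emph{Ann. Statist.} 47.

Zhao, H. and Wang, T. (2025). Simulation-free extrapolation for misspecified models induced by categorizing an error-prone continuous covariate. arXiv:2509.06118.
\endgroup

\end{document}
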